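\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\RR{\mathbb{R}}
\newcommand\cA{\mathcal{A}}
\newcommand\cF{\mathcal{F}}
\newcommand\cL{\mathcal{L}}
\newcommand\cP{\mathcal{P}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Critical Kimura diffusions and reflected diffusions]{Existence and uniqueness for Kimura diffusions with critical singular drift and for obliquely reflected diffusions in domains with corners}
\author{Claude}
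\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove existence, uniqueness in law and the strong Markov property for Kimura stochastic differential equations whose drift has singularities of the scale-invariant order $x_j^{-1/2}$. The leading coefficients need only be continuous, and neither the singular drift nor the correlations need be small. Apart from ellipticity, the one structural hypothesis is that a matrix formed from the coefficients is completely-$\cS$, and for constant coefficients this is necessary. The result is a case of a theorem on curved polyhedra which also covers semimartingale diffusions with oblique reflection. That theorem extends the uniqueness results of Taylor--Williams and Dai--Williams to variable coefficients and curved faces, in every dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kimura diffusions are models for gene frequencies. In local coordinates they live in $[0,\infty)^n\times\RR^m$, and the variance of each of the first $n$ coordinates vanishes linearly on the corresponding face. Pop \cite{Pop} studied such diffusions with additional drifts of size $x_j^{-q}$. For small $q$, in particular $q<1/4$, these drifts can be removed by Girsanov's Theorem. We are concerned with the exponent $q=1/2$, that is, with the system
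\begin{equation}\label{eq:Kimura}
\begin{aligned}
dX_i&=\Big(b_i+\sqrt{X_i}\,g_i+\sqrt{X_i}\sum_{j=1}^n \frac{f_{ij}}{\sqrt{X_j}}\Big)dt+\sqrt{X_i}\sum_{k=1}^{n+m}\sigma_{ik}\,dW_k,\\
dY_l&=\Big(g_{n+l}+\sum_{j=1}^n\frac{f_{n+l,j}}{\sqrt{X_j}}\Big)dt+\sum_{k=1}^{n+m}\sigma_{n+l,k}\,dW_k,
\end{aligned}
\end{equation}
where $1\le i\le n$, $1\le l\le m$, and all coefficients are evaluated at $(X(t),Y(t))$. This exponent is critical: under the dilations $(x,y,t)\mapsto(r^2x,ry,r^2t)$, the terms containing $f$ scale like the noise. They are therefore not a perturbation, and they can determine whether the process reaches a corner and whether it can leave one.

In the variables $2\sqrt{X_i}$, system \eqref{eq:Kimura} becomes an instance of
\begin{equation}\label{eq:main}
dZ=g(Z)\,dt+\sigma(Z)\,dW+\sum_j v_j(Z)\,dL_j,\qquad \phi_j(Z)\,dL_j=c_j(Z)\,dt .
\end{equation}
Here $Z$ takes values in a domain $S$ with faces $\{\phi_j=0\}$, the processes $L_j$ are continuous and nondecreasing, and $c_j\ge0$. If $c_j>0$, the $j$-th face repels the process in the oblique direction $v_j$, with the strength of a Bessel drift. If $c_j\equiv0$, then $L_j$ grows only on the face, and the process is obliquely reflected there.

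Our main result, Theorem \ref{thm:main}, is that \eqref{eq:main} is well posed on every domain that is locally $C^2$-diffeomorphic to a convex polyhedron, provided the directions $v_j$ satisfy the completely-$\cS$ condition. The matrix $\sigma\sigma^*$ is positive definite and continuous, and $v_j$ and $c_j$ are continuous. H\"older continuity of $v_j$ is required only near smooth boundary points where $c_j$ vanishes. The consequence for \eqref{eq:Kimura} is Theorem \ref{thm:Kimura}.

\subsection{Outline of the article}
In \S\ref{sec:setting} we state the theorems, construct solutions, and reduce uniqueness to the case of nearly constant coefficients on a cone $\Gamma\times\RR^m$, where $\Gamma\subset\RR^n$ contains no line. We then argue by induction on $n$. Thus solutions are known to be unique until they reach the edge $\{0\}\times\RR^m$.

The inductive step compares two exponents. In \S\ref{sec:constant} we show that a solution at distance $r$ from the edge escapes to distance $1$, without touching the edge, with probability at least $r^\beta$. We also prove a Liouville theorem for harmonic functions of growth $p$, for some $p>\beta$. At a corner, two facts make this possible: the cone $\Gamma$ has a spectral gap, and the completely-$\cS$ condition allows $\beta<1$. In \S\ref{sec:uniqueness} we deduce that the largest and the smallest resolvent, taken over all solutions, vary by $O(r^p)$ as one leaves the edge in a suitable direction. If they differed, their difference would attain its maximum on the edge and would fall off by at least a multiple of $r^\beta$. This is impossible. No estimate of second derivatives near the boundary is needed.

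\subsection{Applications of the main results}
Taking $c_j\equiv0$ gives existence and uniqueness in law of semimartingale reflecting diffusions with state-dependent covariance and reflection directions, in polyhedra and in domains with curved corners of any dimension. Such processes arise as heavy traffic limits of stochastic networks. Kang and Williams \cite{KangWilliams} identify the limit points of a large class of approximations as reflecting Brownian motions in piecewise smooth domains, and obtain convergence when uniqueness in law is known. Theorem \ref{thm:main} supplies this uniqueness on curved polyhedra.

Taking $c_j\equiv2$ on $[0,\infty)^n\times\RR^m$ gives \eqref{eq:Kimura}. Reflecting and repelling faces may also occur together, and $c_j$ may vanish on only part of a face.

\subsection{Comparison with previous research}
For Kimura diffusions without singular drift, uniqueness was proved in \cite{ABBP} for continuous coefficients and diagonal covariance, and in \cite{BassPerkins} for H\"older coefficients and small correlations. In \cite{EpsteinMazzeo,Pop} the correlations involving $X_i$ vanish on $\{x_i=0\}$, and \cite{Pop} adds the subcritical drifts mentioned above, with uniqueness among Markov solutions. Theorem \ref{thm:Kimura} allows critical drifts and arbitrary correlations, and gives uniqueness among all weak solutions. It does not contain these earlier results: when $f=0$ it requires $b_i>(\sigma\sigma^*)_{ii}/4$ on $\{x_i=0\}$, which is the threshold for the time integrability of $X_i^{-1/2}$. Oblique Bessel repulsion with constant coefficients in a quadrant was studied by L\'epingle \cite{Lepingle}. The recent articles \cite{GuasoniMayerhofer,XiongXu} treat a different question, pathwise uniqueness for square-root equations.

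For reflected diffusions in smooth domains, uniqueness is due to Stroock and Varadhan \cite{SV71}. With corners and \emph{constant} coefficients, it was proved by Varadhan and Williams \cite{VaradhanWilliams} in a wedge, by Taylor and Williams \cite{TaylorWilliams} in an orthant under the completely-$\cS$ condition, and by Dai and Williams \cite{DaiWilliams} in convex polyhedra. Dupuis and Ishii \cite{DupuisIshii} allow variable coefficients, under stronger hypotheses on the directions which yield pathwise uniqueness. Pathwise uniqueness can fail under the completely-$\cS$ condition \cite{BassBurdzy}. The closest results are those of Costantini and Kurtz, who treat variable coefficients at an isolated singular point \cite{CK1} and, under optimal conditions, in two-dimensional domains \cite{CK2}. Their domains include shapes that are not curved polyhedra. To our knowledge, uniqueness with variable coefficients under the completely-$\cS$ condition alone was open in every dimension $d\ge3$, even for smooth coefficients on $[0,\infty)^2\times\RR$. The new difficulty there is that the singular set has positive dimension and the coefficients vary along it.

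Several of our tools come from this literature. The induction on the number of constrained variables and the use of the Krein--Rutman theorem follow \cite{TaylorWilliams}; the latter idea goes back to \cite{BassPardoux,KwonWilliams}. Lemma \ref{lem:osc} is a version of the oscillation inequalities of \cite{BernardElKharroubi,DaiWilliams,KangWilliams}, and Lemma \ref{lem:charge} extends a theorem of \cite{ReimanWilliams}. The regularity proof uses the compactness method of \cite{Caffarelli}. The view of weak uniqueness as a problem of removable singularities appears, for elliptic equations with discontinuous coefficients, in \cite{Krylov,Safonov}.

\subsection{Notations and conventions}
We write $a=\sigma\sigma^*$, and $|L|=\sum_j|L_j|$ for vectors indexed by the faces. The ball $B_r(z)$ is closed, and $B_r=B_r(0)$. Suprema and oscillations over balls are taken within the state space. A square matrix $V$ is \emph{completely-$\cS$} if, for each principal submatrix $V_I$, there is a vector $\xi\ge0$ such that all entries of $V_I\xi$ are positive. This property is invariant under transposition \cite[Lemma 3]{ReimanWilliams}. The constant $C$ may change from line to line.

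\section{Diffusions with critical boundary drift}\label{sec:setting}

\subsection{Statement of the main results}

\begin{defn}[Curved polyhedra]
Let $S\subset\RR^d$ be closed, let $\phi_j:S\to[0,\infty)$ be finitely many continuous functions, and put $I(z)=\{j:\phi_j(z)=0\}$. We call $S$ a \emph{curved polyhedron} if each $z_0\in S$ has a neighborhood $U\subset\RR^d$, a $C^2$ diffeomorphism $\Phi$ on $U$ with $\Phi(z_0)=0$, and unit vectors $\nu_j$, $j\in I(z_0)$, with the following properties.
\begin{enumerate}
\item[1.] The cone $K=\{z:\nu_j\cdot z\ge0,\ j\in I(z_0)\}$ has nonempty interior, and none of its defining inequalities is redundant.
\item[2.] We have $\Phi(S\cap U)=K\cap\Phi(U)$, and $\phi_j=h_j\,\nu_j\cdot\Phi$ on $S\cap U$ for $j\in I(z_0)$, with $h_j$ positive and continuous.
\end{enumerate}
The rank of the vectors $\nu_j$ is the \emph{depth} of $z_0$, and of $K$. We denote by $\nu_j(z)$ the inward unit normal to the face $\{\phi_j=0\}$.
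\end{defn}

Convex polyhedra with nonempty interior and compact $C^2$ domains whose faces meet transversally are examples. Let $\cR$ be the set of points $z$ that lie on exactly one face, say the $j$-th, and satisfy $c_j(z)=0$.

\begin{assump}[Coefficients of equation \eqref{eq:main}]\label{assump}
The functions $g$ and $\sigma:S\to\RR^{d\times d}$ are Borel, and the following hold.
\begin{enumerate}
\item[1.] The functions $a$, $v_j$ and $c_j$ are continuous on $S$, the matrix $a(z)$ is positive definite, and $c_j\ge0$.
\item[2.] If $I\neq\emptyset$ and $z$ is in the closure of $\{z':I(z')=I\}$, then there are $\lambda_i\ge0$ such that
\begin{equation}\label{eq:S}
\sum_{i\in I}\lambda_i\,\nu_i(z)\cdot v_j(z)>0,\quad\forall\, j\in I.
\end{equation}
\item[3.] If $z\in\cR$ and $I(z)=\{j\}$, then $v_j$ is H\"older continuous near $z$.
\item[4.] The function $|g|^2/(1+\sum_jc_j\phi_j^{-1}\mathbf 1_{\{\phi_j>0\}})$ is locally bounded.
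\end{enumerate}
\end{assump}

When the normals at $z$ are linearly independent, condition 2 says that $(\nu_i(z)\cdot v_j(z))_{i,j\in I(z)}$ is completely-$\cS$.

A \emph{weak solution} of \eqref{eq:main} consists of a Brownian motion $W$ on a filtered probability space and continuous adapted processes $Z$ and $L$ satisfying \eqref{eq:main}, where $Z\in S$ and each $L_j$ is nondecreasing with $L_j(0)=0$. Solutions are defined up to the explosion time, the limit of the exit times of $Z$ from bounded sets. This time is infinite if $S$ is compact.

\begin{thm}[Existence, uniqueness and the strong Markov property]\label{thm:main}
Let $S$ be a curved polyhedron, and suppose that Assumption \ref{assump} holds. For every $z\in S$, equation \eqref{eq:main} has a weak solution with $Z(0)=z$. The law of $(Z,L)$ is unique, and $Z$ is a strong Markov process. Moreover, $Z$ spends zero time on $\partial S$, and the measures $dL_j$ do not charge $\{t:Z(t)\in\partial S\setminus\cR\}$.
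\end{thm}

A weak solution of \eqref{eq:Kimura} takes values in $[0,\infty)^n\times\RR^m$ and is required to satisfy $\int_0^tX_j^{-1/2}ds<\infty$, for every $j$ and every $t$ before explosion.

\begin{thm}[Kimura diffusions with critical singular drift]\label{thm:Kimura}
Suppose that $b$, $f$ and $a=\sigma\sigma^*$ are continuous on $[0,\infty)^n\times\RR^m$, that $a$ is positive definite, that $\sigma$ and $g$ are Borel, and that $|g|/(1+\sum_jx_j^{-1/4})$ is bounded on bounded sets. Put
\begin{equation}\label{eq:V}
V_{ij}=f_{ij}+\delta_{ij}\big(b_j-\tfrac14a_{jj}\big),\qquad 1\le i\le n+m,\quad 1\le j\le n .
\end{equation}
Assume that at each boundary point the matrix $(V_{ij})$, restricted to the indices with $x_i=x_j=0$, is completely-$\cS$. Then \eqref{eq:Kimura} has a weak solution from every initial point. It is unique in law and has the strong Markov property.
\end{thm}

\begin{rmk}[Necessity of the completely-$\cS$ condition]
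Suppose that $b$, $f$ and $a$ are constant and that $(V_{ij})_{i,j\le n}$ is not completely-$\cS$. By the theorem of the alternative, there are $I$ and a nonzero $\lambda\ge0$ with $\lambda^*V_I\le0$. Consider a solution starting at a point where exactly the coordinates $x_i$, $i\in I$, vanish. By \eqref{eq:sqrt} below, after stopping and an equivalent change of measure, $\sum_{i\in I}\lambda_i\sqrt{X_i}$ is a nonnegative local supermartingale starting from $0$. It therefore vanishes, although its quadratic variation is positive. Hence no such solution exists. This is the argument used in \cite{ReimanWilliams} for reflected Brownian motion.
\end{rmk}

\subsection{Existence of weak solutions on a cone}\label{subsec:cone}
Fix a cone $K$ of depth $n\geq1$, with $\phi_j(z)=\nu_j\cdot z$. After a rotation, $K=\Gamma\times\RR^m$, where $\Gamma\subset\RR^n$ contains no line. We write $z=(x,y)$ and call $\{x=0\}$ the \emph{edge}. Fix also a constant triple $\Theta^0=(a^0,v^0,c^0)$ satisfying Assumption \ref{assump} on $K$. On the cone we always take $g=0$.

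For each nonempty set of the form $I=I(z)$, choose the weights in \eqref{eq:S} strictly positive, and define the linear function $\rho_I=\sum_{i\in I}\lambda_i\phi_i$. Put $\rho=\rho_{I(0)}$. On $K$ this function is comparable to $|x|$, so $\Sigma=\{x\in\Gamma:\rho(x)=1\}$ is compact. We denote by $T_r$ the hitting time of $\{\rho=r\}$.

Let $\cA_\eps$ be the class of triples $\Theta=(a,v,c)$ that satisfy Assumption \ref{assump} on $K$ and $\sup_K|\Theta-\Theta^0|\le\eps$. We only consider $\eps\le\eps_0$, where $\eps_0$ is so small that on $\cA_{\eps_0}$ the matrix $a$ is uniformly elliptic and the numbers $\rho_I(v_j(z))$, $j\in I$, have a positive lower bound. We decrease $\eps_0$ once more in Lemma \ref{lem:estimates}.

Let $\cP(z)$ be the set of laws of solutions $(Z,L)$ with $Z(0)=z$. Equivalently, on the canonical space with its filtration $\{\cF_t\}$, the constraint in \eqref{eq:main} holds and
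\[
M=Z-z-\sum_j\int v_j(Z)\,dL_j
\]
is a martingale with quadratic variation $\int a(Z)\,dt$. As for any martingale problem, these sets are stable under conditioning at stopping times and under concatenation \cite[\S\S6.1--6.2]{SV}. If $z_0$ is on the edge and $r>0$, then
\begin{equation}\label{eq:scaling}
\big(r^{-1}(Z(r^2t)-z_0),\ r^{-1}L(r^2t)\big)
\end{equation}
is a solution for the coefficients $\Theta(z_0+r\,\cdot)$. These belong to $\cA_\eps$ whenever $\Theta$ does.

\begin{lem}[Oscillation inequality]\label{lem:osc}
Let $\delta>0$, and let $w=\chi+\sum_jv_j^0l_j$ be a path in $K$ on $[s,t]$. Suppose that $\chi$ and $l_j$ are continuous, and that $l_j$ is nondecreasing and grows only when $\phi_j(w)\le\delta$. Then $|l(t)-l(s)|\le C(\osc_{[s,t]}\chi+\delta)$, where $C=C(K,v^0)$.
\end{lem}

\begin{proof}
We use induction on the depth, the case of depth $0$ being trivial. Put $\omega=\osc\chi+\delta$, and let $t_1$ be the first time at which $\rho(w)\ge R\omega$, or $t_1=t$ if there is no such time. Since $\rho(v^0_j)>0$ for all $j$, applying $\rho$ to the equation gives $|l(t_1)-l(s)|\le C(R+1)\omega$.

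Suppose that $t_1<t$. By compactness of $\Sigma$, there are $\eta=\eta(K,\rho)>0$ and a point $z'$ off the edge such that $\phi_j(w(t_1))\ge\eta R\omega$ for all $j\notin I(z')$. Until one of these functions falls to $\delta$, the path satisfies our hypotheses in the cone $\{\phi_j\ge0,\ j\in I(z')\}$, which has smaller depth. During that period $l$ and $w$ move by at most $C'\omega$, with $C'$ independent of $R$. If $\eta R>C'+1$, the period lasts until time $t$.
\end{proof}

\begin{lem}[A priori estimates and compactness]\label{lem:estimates}
If $\eps_0$ is small enough, every solution with coefficients in $\cA_{\eps_0}$ is global and satisfies
\begin{gather}
\osc_{[s,t]}Z+|L(t)-L(s)|\le C\Big(\osc_{[s,t]}M+\sqrt{t-s}\Big),\label{eq:osc}\\
\EE\int_0^t\mathbf 1_{\{\phi_j(Z)\le\delta\}}\,ds\le C\delta\sqrt t,\quad\forall\,\delta>0.\label{eq:occupation}
\end{gather}
If $\Theta_k\to\Theta$ locally uniformly within $\cA_{\eps_0}$ and $z_k\to z$, then any sequence of solutions for $\Theta_k$ starting from $z_k$ is tight. Its limit points are solutions for $\Theta$ starting from $z$.
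\end{lem}

\begin{proof}
Apply Lemma \ref{lem:osc} to $w=Z$, with $l_j=\int\mathbf 1_{\{\phi_j(Z)\le\delta\}}dL_j$ and $\delta=\sqrt{t-s}$. The increment of $L-l$ is at most $C(t-s)/\delta$, so
\[
\osc\chi\le\osc M+C\eps_0|l(t)-l(s)|+C\sqrt{t-s}.
\]
For small $\eps_0$ the middle term can be absorbed, and \eqref{eq:osc} follows. In particular, there is no explosion and $\EE|Z(t)-z|+\EE|L(t)|\le C\sqrt t$. To obtain \eqref{eq:occupation}, apply It\^o's formula to $G(\phi_j(Z))$, where $G''\ge\mathbf 1_{[0,\delta]}$ and $|G'|\le2\delta$.

Tightness follows from \eqref{eq:osc}. The defining properties of a solution pass to the limit, since $(Z,L)\mapsto\int G(Z)\,dL_j$ is continuous on path space for continuous $G$.
\end{proof}

By \eqref{eq:osc}, the variable $t^{-1/2}(\osc_{[0,t]}Z+|L(t)|)$ has uniform Gaussian tails. By \eqref{eq:occupation}, solutions spend zero time on $\partial K$, and $T_r<\infty$ almost surely if $\rho(Z(0))\le r$.

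\begin{lem}[Existence on a cone]\label{lem:existence}
For $\Theta\in\cA_{\eps_0}$ and $z\in K$, the set $\cP(z)$ is nonempty.
\end{lem}

\begin{proof}
For $h>0$, start from an interior point $z_h$, where $z_h\to z$ as $h\to0$. Solve the first equation in \eqref{eq:main} in the interior of $K$ with
\[
dL_j=\big(c_j\phi_j^{-1}+h^2\phi_j^{-3}\big)(Z)\,dt,
\]
up to the time $\zeta$ at which $Z$ leaves all compact subsets of the interior. The proof of \eqref{eq:osc}, with $\delta=\sqrt{t-s}+h$, gives \eqref{eq:osc} with an additional term $Ch$. Hence on $\{\zeta<\infty\}$ the process $L$ is bounded, and $Z$ converges to a boundary point. Let $I$ be the index set of that point. Close to time $\zeta$, the drift of $\log\rho_I(Z)$ is at least $C^{-1}h^2\rho_I^{-4}-O(\rho_I^{-2})$, which is positive. Since $\log\rho_I(Z)\to-\infty$, its continuous local martingale part tends to $-\infty$. This has probability zero, so $\zeta=\infty$.

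The laws are tight as $h\to0$. Distinguishing the cases $\phi_j\le\sqrt h$ and $\phi_j>\sqrt h$, we have
\[
0\le\phi_j\,dL_j-c_j\,dt=h^2\phi_j^{-2}dt\le\sqrt h\,dL_j+h\,dt .
\]
Therefore every limit point belongs to $\cP(z)$.
\end{proof}

\subsection{Localization}
We call the pair $(K,\Theta^0)$ \emph{exceptional} if $n=1$ and $c^0=0$, and \emph{regular} otherwise. The exceptional case is that of reflection in a half-space. Theorem \ref{thm:main} will be deduced from the following statement.

\begin{prop}[Uniqueness on a cone]\label{prop:cone}
There is $\eps=\eps(K,\Theta^0)>0$ with the following property. Let $\Theta\in\cA_\eps$, and in the exceptional case assume that $v$ is H\"older continuous on $K$. Then $\cP(z)$ has exactly one element for each $z\in K$. In the regular case, $d|L|$ does not charge the times at which $Z$ is on the edge.
\end{prop}

In depth $0$ we have $K=\RR^d$, and uniqueness is the theorem of Stroock and Varadhan for continuous uniformly elliptic covariances \cite[Theorem 7.2.1]{SV}.

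\begin{lem}[Reduction to cones]\label{lem:localization}
Suppose that Proposition \ref{prop:cone} holds in all depths up to $k$. Under the hypotheses of Theorem \ref{thm:main}, let $O\subset S$ be the relatively open set of points of depth at most $k$. Then the conclusions of Theorem \ref{thm:main} hold for solutions started in $O$, up to the time at which they leave all compact subsets of $O$.
\end{lem}

\begin{proof}
Fix $z_0\in O$ and pass to a chart. By It\^o's formula, \eqref{eq:main} becomes an equation of the same form near the origin of a cone $K$, and Assumption \ref{assump} is preserved. The second derivatives of $\Phi$ and the terms $v_jc_j/\phi_j$ with $j\notin I(z_0)$ are absorbed into $g$, and $c_j$ is divided by $h_j$. By condition 2, the constant triple $\Theta^0=\Theta(0)$ satisfies Assumption \ref{assump} on all of $K$. Compose $\Theta$ with the radial retraction onto a small ball, and set $g=0$ outside that ball. Proposition \ref{prop:cone} applies to the resulting triple, so the modified equation without $g$ is well posed. Its solution depends continuously on the initial point, by Lemma \ref{lem:estimates}.

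Condition 4 gives $\int_0^t|g(Z)|^2ds\le C(t+|L(t)|)$. When $g$ is absent, $|L(t)|$ has Gaussian tails. Thus Novikov's condition holds, and Girsanov's Theorem produces a solution with the drift $g$. Conversely, we can remove $g$ from any solution up to the time at which $t+|L(t)|$ reaches a given level, using a density that is a functional of $(Z,L)$. Hence the modified equation with $g$ is also well posed.

These local solutions are patched at successive exit times, as in \cite[\S6.6]{SV}. The exit times do not accumulate in a compact subset of $O$, by \eqref{eq:osc} and the uniform moment bounds on the Girsanov densities. This proves existence and uniqueness, and the strong Markov property follows by conditioning. The zero occupation time follows from \eqref{eq:occupation}. Finally, $(O\cap\partial S)\setminus\cR$ is covered by the edges of countably many regular charts, which gives the assertion about $dL_j$.
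\end{proof}

\subsection{Continuity of harmonic functions}
We return to the cone $K$. Since uniqueness is not yet known, we ask for the mean value property only along some solution.

\begin{defn}[Almost harmonic functions]
Let $O\subset K$ be relatively open and let $\kappa\ge0$. A Borel function $u$ on $K$, bounded in absolute value by a polynomial, is \emph{$\kappa$-harmonic in $O$} if for each $z\in O$ there is $\PP\in\cP(z)$ such that
\begin{equation}\label{eq:harmonic}
|\EE_\PP\, u(Z(\tau))-u(z)|\le\kappa(1+|z|+t)\sqrt t
\end{equation}
for all $t>0$ and all stopping times $\tau$ bounded by $t$ and by the exit time from $O$. If $\kappa=0$, we say that $u$ is \emph{harmonic}.
\end{defn}

We use the Krylov--Safonov estimate \cite{KrylovSafonov} in the following form. Let $U$ be a convex open set of diameter at most $R$. Consider a diffusion whose drift is bounded by $R$ in $U$, and whose covariance there has eigenvalues in $[R^{-1},R]$. Suppose that the initial point and a compact set $F$ of measure at least $R^{-1}$ are at distance at least $R^{-1}$ from $U^c$. Then the diffusion hits $F$ before time $1$, and before leaving $U$, with probability bounded below in terms of $d$ and $R$.

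\begin{lem}[Decay of oscillations]\label{lem:Holder}
There are $N>1$ and $\eta>0$ with the following property. If $\Theta\in\cA_{\eps_0}$, the function $u$ is $\kappa$-harmonic in $O$, $r\le1$, and $K\cap B_{Nr}(z_0)\subset O$ with $z_0\in K$, then
\[
\osc_{B_r(z_0)}u\le(1-\eta)\osc_{B_{Nr}(z_0)}u+C\kappa(1+|z_0|)r .
\]
Consequently, a locally uniformly bounded family of such functions, with $\kappa$ bounded, is equicontinuous on compact subsets of $O$.
\end{lem}

\begin{proof}
Fix a vector $e$ with $\phi_j(e)\ge2$ for all $j$, and put $B^*=B_r(z_0+re)$. Consider any solution starting in $B_r(z_0)$. By \eqref{eq:occupation}, there is $\delta\in(0,1)$ such that it stays in $\{\min_j\phi_j\le\delta r\}$ throughout $[0,r^2]$ with probability at most $1/4$. By \eqref{eq:osc}, there is $N>2|e|+2$ such that it leaves $B_{Nr/2}(z_0)$ by time $r^2$ with probability at most $1/4$. In the convex set $\{\min_j\phi_j>\delta r/2,\ |z-z_0|<Nr\}$ the drift is at most $C/(\delta r)$. We now apply the rescaled Krylov--Safonov estimate. It shows that every compact set $F\subset B^*$ with $|F|\ge|B^*|/3$ is hit by time $2r^2$, and before $|Z-z_0|$ reaches $Nr$, with probability at least some constant $2\eta>0$.

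Let $u_-$ and $u_+$ be the infimum and supremum of $u$ on $B_{Nr}(z_0)$. Replacing $u$ by $-u$ if necessary, we can choose $F$ so that $u\ge(u_-+u_+)/2$ on $F$. Apply \eqref{eq:harmonic} at the first of the three times just mentioned. This gives $u\ge u_-+\eta(u_+-u_-)-C\kappa(1+|z_0|)r$ on $B_r(z_0)$.
\end{proof}

\section{The model equation at an edge}\label{sec:constant}

From now until the end of the proof of Proposition \ref{prop:cone}, we assume that the proposition holds in all depths less than $n$. Points off the edge have depth less than $n$. Thus Lemma \ref{lem:localization} gives, for every $\Theta\in\cA_{\eps_0}$:
\begin{equation}\label{eq:induction}
\text{all elements of $\cP(z)$ agree up to time $T_0$.}
\end{equation}
If the coefficients are constant and $Z=(X,Y)$, then $(X,L)$ solves an equation of the form \eqref{eq:main} on $\Gamma$. We call it the \emph{transversal equation}. Property \eqref{eq:induction} holds for it as well.

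\subsection{The probability of escape from the edge}
For the transversal equation of $\Theta^0$, define
\[
Q\varphi(x)=\EE_{x/2}\big[\varphi(X(T_1));\,T_1<T_0\big],\qquad x\in\Sigma,\quad\varphi\in C(\Sigma).
\]
By \eqref{eq:induction}, conditioning and scaling,
\begin{equation}\label{eq:Qk}
Q^k\varphi(x)=\EE_{2^{-k}x}\big[\varphi(X(T_1));\,T_1<T_0\big].
\end{equation}

\begin{lem}[Spectral gap]\label{lem:gap}
In the regular case there are $\alpha\in[0,1)$, $\alpha_1>\alpha$, a strictly positive function $\psi\in C(\Sigma)$ and a linear functional $\pi$ such that $Q\psi=2^{-\alpha}\psi$ and
\begin{equation}\label{eq:gap}
\|Q^k\varphi-2^{-k\alpha}\pi(\varphi)\psi\|_\infty\le C2^{-k\alpha_1}\|\varphi\|_\infty,\quad\forall\,k\ge0 .
\end{equation}
\end{lem}

\begin{proof}
The function $x\mapsto\EE_x[\varphi(X(T_1));T_1<T_0]$ is harmonic in $\{0<\rho<1\}$. By Lemma \ref{lem:Holder}, $Q$ is therefore a compact operator on $C(\Sigma)$.

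Let $\varphi\ge0$ be nonzero. The process visits the interior of $\Gamma$ before the time $\tau=T_0\wedge T_1$, and there it is a nondegenerate Brownian motion with locally bounded drift. With positive probability it then stays close to a segment that crosses $\Sigma$ at an interior point of $\Gamma$ where $\varphi>0$. Hence $Q\varphi>0$ everywhere. For a compact operator with this property, the Krein--Rutman theorem \cite[Theorem 19.3]{Deimling} states that the spectral radius is a positive, algebraically simple eigenvalue with a strictly positive eigenfunction, and that the rest of the spectrum lies in a smaller disc. This proves \eqref{eq:gap}, and $\alpha\ge0$ because $Q1\le1$.

It remains to prove that $\alpha<1$. By optional stopping,
\[
Q1(x)=\EE_{x/2}\,\rho(X(\tau))=\frac12+\sum_j\rho(v^0_j)\,\EE_{x/2}L_j(\tau).
\]
We claim that $L(\tau)\ne0$ with positive probability. This is clear if some $c_j^0$ is positive. Otherwise $n\ge2$. If $L(\tau)=0$ almost surely, then a nondegenerate Brownian motion stays in $\Gamma$ until it leaves the slab $\{0<\rho<1\}\subset\RR^n$. This is impossible, since the slab is connected and unbounded while its intersection with $\Gamma$ is bounded. Therefore $2^{-\alpha}\ge\min_\Sigma Q1>1/2$.
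\end{proof}

We now fix two exponents $\beta<p$. In the regular case we choose them so that
\begin{equation}\label{eq:exponents}
\alpha<\beta<p<\min\{1,\alpha_1\}.
\end{equation}
In the exceptional case we take $\beta=1$ and $1<p<1+\theta$, where $\theta\in(0,1)$ is a H\"older exponent of $v$.

\begin{lem}[Escape estimate]\label{lem:escape}
There are $\eps>0$ and a sequence $r_i\downarrow0$ such that every solution with $\Theta\in\cA_\eps$ and $\rho(Z(0))=r_i$ satisfies $\PP(T_1<T_0)\ge r_i^\beta$.
\end{lem}

\begin{proof}
In the exceptional case this holds because $\rho(Z)$ is a submartingale. In the regular case we have $Q^k1\ge2^{-k\alpha}\psi/\max\psi$, so we can fix $k\geq1$ with $\min Q^{k+1}1>2^{-k\beta}$. We claim that the estimate holds with $r_1=2^{-k}$ if $\eps$ is small.

Suppose not. Then there are counterexamples with $\eps\to0$, and by translation we may assume that they start with $y=0$. By Lemma \ref{lem:estimates}, a subsequence converges to a solution for $\Theta^0$. The event that $\rho(Z)$ exceeds $1$ before it vanishes is open in path space. Its probability under the limit is therefore at most $2^{-k\beta}$. On the other hand, this probability is at least $\PP(T_2<T_0)\ge\min Q^{k+1}1$, a contradiction.

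The estimate for $r_i=2^{-ki}$ follows from the claim by \eqref{eq:scaling} and successive conditioning.
\end{proof}

\begin{lem}[The process $L$ is determined by $Z$]\label{lem:charge}
Let $\Theta\in\cA_\eps$, with $\eps$ as in Lemma \ref{lem:escape}. In the regular case, $d|L|$ does not charge the times at which $Z$ is on the edge. In both cases, $L$ is a measurable functional of $Z$, the same for all solutions.
\end{lem}

\begin{proof}
In the regular case, consider a solution starting on the edge. Let $[\tau_k,\tau'_k]$ be the successive intervals that begin when $\rho(Z)=0$ and end when $\rho(Z)=r_i$. By optional stopping applied to $\rho(Z)$,
\[
\EE\big[\,|L(\tau_k')-L(\tau_k)|\ \big|\ \cF_{\tau_k}\big]\le Cr_i\quad\text{on }\{\tau_k<\infty\}.
\]
By Lemma \ref{lem:escape}, the expected number of these intervals that begin before $T_1$ is at most $r_i^{-\beta}$. Hence
\[
\EE\int_0^{T_1}\mathbf 1_{\{\rho(Z)=0\}}\,d|L|\le Cr_i^{1-\beta}\longrightarrow0 .
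\]
Conditioning at the successive returns from $\{\rho=1\}$ to the edge, and at the first visit to the edge, proves the first assertion.

Together with Lemma \ref{lem:localization}, this shows that $d|L|$ charges no points of depth at least $2$. Let $\Lambda_j$ be the right local time at $0$ of $\phi_j(Z)$, which is a functional of $Z$. Tanaka's formula gives $d\Lambda_j=2\,\mathbf 1_{\{\phi_j(Z)=0\}}d\phi_j(Z)$. Since $Z$ spends zero time on the boundary, it follows that
\begin{equation}\label{eq:L}
dL_j=\mathbf 1_{\{\phi_j(Z)>0\}}\frac{c_j(Z)}{\phi_j(Z)}\,dt+\mathbf 1_{\{I(Z)=\{j\}\}}\frac{d\Lambda_j}{2\,\nu_j\cdot v_j(Z)}.
\end{equation}
For $n=1$ this formula holds for every $\Theta\in\cA_{\eps_0}$, as there are no points of depth $2$.
\end{proof}

\subsection{A Liouville theorem}

\begin{lem}[Harmonic functions of slow growth]\label{lem:Liouville}
Let $\Theta^*\in\cA_{\eps_0}$ be constant. Let $u$ be continuous and harmonic in $K$ for $\Theta^*$, with $|u(z)|\le C(1+|z|)^p$.
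\begin{enumerate}
\item[(a)] In the regular case, let $\Theta^*=\Theta^0$ and let $p$ satisfy \eqref{eq:exponents}. Suppose that $m=0$, or that the transversal equation has a unique solution in law from every point. Then $u$ is constant.
\item[(b)] If $n=1$ and $p<2$, then $u$ is affine and $v^*\cdot\nabla u=0$.
\end{enumerate}
\end{lem}

\begin{proof}
\setcounter{step}{0}
\begin{step}[Functions of $x$ alone]\label{step:x}
Suppose that $u$ does not depend on $y$, and subtract a constant so that $u(0)=0$. For some solution starting from the vertex of $\Gamma$ we have
\begin{equation}\label{eq:mean}
\EE\,u(X(T_r))=0,\quad\forall\,r>0 .
\end{equation}
If $n=1$, this says that $u\equiv0$. In case (a), put $\varphi_R(x)=u(Rx)$ for $x\in\Sigma$. By \eqref{eq:induction} and \eqref{eq:Qk}, we have $u(2^{-k}Rx)=Q^k\varphi_R(x)$. If $\pi(\varphi_R)\ne0$, then \eqref{eq:gap} shows that for large $k$ the function $u$ is strictly positive, or strictly negative, on $2^{-k}R\Sigma$. This contradicts \eqref{eq:mean}, so $\pi(\varphi_R)=0$ for all $R$. Taking $R=2^kr$ in \eqref{eq:gap}, we find
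\[
\sup_{r\Sigma}|u|\le C2^{-k\alpha_1}(1+2^kr)^p\longrightarrow0\quad\text{as }k\to\infty .
\]
Thus $u\equiv0$. This proves the lemma when $m=0$.
\end{step}

\begin{step}[The variables along the edge]
Let $m\ge1$. The transversal equation has unique solutions in law. In case (a) this is assumed. In case (b), It\^o's formula shows that $X^2$ is a constant multiple of a squared Bessel process, and $L$ is given by \eqref{eq:L}.

Decompose the Brownian motion $M=(M^x,M^y)$ by writing $M^y=HM^x+B$. Here $H$ is a constant matrix, and $B$ is a nondegenerate $m$-dimensional Brownian motion whose covariation with $M^x$ vanishes. Then $B$ is independent of $(X,L)$; compare \cite{Cherny}. Indeed, after a change of measure by the stochastic exponential of $\int\xi\cdot dB$, where $\xi$ is a deterministic step function, $(X,L)$ solves the same equation and so has the same law. These exponentials are total in $L^2(\sigma(B))$, which gives the independence.

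Thus $Y=y+U+B$, where $U$ is a functional of $(X,L)$. In particular, solutions on $K$ are unique in law, and harmonic functions form a vector space invariant under translations in $y$. If $\gamma_t$ is the density of $B(t)$, then
\[
u(x,y)=\EE_x\int u\big(X(t),U(t)+y'\big)\,\gamma_t(y'-y)\,dy' .
\]
Differentiating and using \eqref{eq:osc}, we get
\[
|\nabla_y^ku(z)|\le Ct^{-k/2}(1+|z|+\sqrt t)^p,\quad\forall\,t>0,\quad k=1,2 .
\]
Let $t\to\infty$. In case (a) we have $p<1$, so $\nabla_yu=0$ and Step \ref{step:x} applies.

In case (b) we obtain $u=u_0(x)+u_1(x)\cdot y$. Each component of $u_1$ is a difference of translates of $u$. It is therefore harmonic, and constant by Step \ref{step:x}. As $v^*$ is transversal to the face, there is a linear function $\ell$ with $\nabla_y\ell=u_1$ and $v^*\cdot\nabla\ell=0$. This function is harmonic, and Step \ref{step:x} shows that $u-\ell$ is constant.
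\end{step}
The lemma is proved.
\end{proof}

\section{Uniqueness and the strong Markov property}\label{sec:uniqueness}

\subsection{Regularity at the edge}
Lemma \ref{lem:Holder} gives H\"older continuity with an exponent that we do not control. The Liouville theorem raises the exponent to $p$ at points of the edge.

\begin{lem}[Improved regularity]\label{lem:regularity}
In the regular case, suppose that $m=0$ or that the transversal equation of $\Theta^0$ has unique solutions in law. There is $\eps>0$ with the following property. Let $\Theta\in\cA_\eps$, with $v$ H\"older continuous of exponent $\theta$ in the exceptional case. Let $u$ be a bounded Borel function such that, for each $z\in K$, some $\PP\in\cP(z)$ satisfies
\begin{equation}\label{eq:resolvent}
|\EE_\PP\,u(Z(\tau))-u(z)|\le C_0\,\EE_\PP\tau\quad\text{for all bounded stopping times }\tau,
\end{equation}
with $C_0$ independent of $z$. Then for each $z_0$ on the edge there is $e\in K$, independent of $u$, such that $\rho(e)=1$ and
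\begin{equation}\label{eq:regularity}
u(z_0+re)-u(z_0)=O(r^p)\quad\text{as }r\downarrow0 .
\end{equation}
\end{lem}

\begin{proof}
We may assume that $z_0=0$, $|u|\le1$ and $C_0\le1$. In the regular case, let $\Theta^*=\Theta^0$, let $\cL$ be the space of constant functions, and let $e\in K$ be any vector with $\rho(e)=1$. In the exceptional case, let $\Theta^*=\Theta(0)$, let $\cL$ be the space of affine functions $\ell$ with $v^*\cdot\nabla\ell=0$, and let $e=v^*/\rho(v^*)$. For a function $w$ put
\[
\omega_w(r)=\min_{\ell\in\cL}\ \sup_{B_r}|w-\ell| .
\]
Elements of $\cL$ are constant in the direction $e$, so it suffices to prove that $\omega_u(r)=O(r^p)$.

\setcounter{step}{0}
\begin{step}[Improvement over one scale]\label{step:one}
We claim that there is $\eps_1>0$, depending only on $K$, $\Theta^0$, $\Theta^*$ and $p$, with the following property. Suppose that $\Theta'\in\cA_{\eps_0}$ satisfies $|\Theta'-\Theta^*|\le\eps_1$ on $B_{1/\eps_1}$, that $w$ is $\eps_1$-harmonic in $K$ for $\Theta'$, and that
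\begin{equation}\label{eq:growth}
\sup_{B_1}|w|\le1,\qquad\omega_w(2^k)\le2^{kp},\quad\forall\,k\ge0 .
\end{equation}
Then $\omega_w(1/2)\le2^{-p}$.

First, \eqref{eq:growth} implies that $|w(z)|\le C(1+|z|)^p$. This is clear in the regular case. In the exceptional case, the best approximations on $B_{2^k}$ and $B_{2^{k+1}}$ differ by at most $C2^{kp}$ at the origin, and their gradients differ by at most $C2^{k(p-1)}$. We sum these bounds, using $p>1$.

Suppose that $w_i$ and $\Theta_i'$ violate the claim with $\eps_1=1/i$. By Lemma \ref{lem:Holder}, a subsequence of $w_i$ converges locally uniformly to a continuous function $w_\infty$ with the same growth bound. Fix $z$, and let $\PP_i$ be the solutions appearing in \eqref{eq:harmonic}. Along a further subsequence they converge to a solution $\PP$ for $\Theta^*$. For $s<t$ and $G\in\cF_s$, apply \eqref{eq:harmonic} at the stopping times $s$ and $s+(t-s)\mathbf 1_G$. This gives
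\[
\big|\EE_{\PP_i}\big[\big(w_i(Z(t))-w_i(Z(s))\big)\mathbf 1_G\big]\big|\le 2i^{-1}(1+|z|+t)\sqrt t .
\]
The same bound then holds with $\mathbf 1_G$ replaced by a continuous $\cF_s$-measurable function with values in $[0,1]$. We can pass to the limit, since \eqref{eq:osc} gives uniform integrability. Hence $w_\infty(Z)$ is a $\PP$-martingale, and $w_\infty$ is harmonic for $\Theta^*$. By Lemma \ref{lem:Liouville} it belongs to $\cL$. Therefore $\omega_{w_i}(1/2)\to0$, a contradiction.
\end{step}

\begin{step}[Iteration]
Take $\eps=\min\{\eps_0,\eps_1\}$ in the regular case and $\eps=\eps_0$ in the exceptional case. For all small $r$, the coefficients $\Theta(r\,\cdot)$ satisfy the hypothesis of Step \ref{step:one}; in the exceptional case this follows from continuity at $0$.

Let $r_0<1$ be a small power of $2$, and put $A=r_0^{-p}$. The inequality $\omega_u(s)\le As^p$ holds for $s\ge r_0$. Suppose that it holds for all powers of two $s\ge r$, where $r\le r_0$ is a power of $2$. Let $\ell\in\cL$ be a best approximation to $u$ on $B_r$. Then
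\[
w(z)=\frac{(u-\ell)(rz)}{Ar^p}
\]
satisfies \eqref{eq:growth}. In the regular case, \eqref{eq:resolvent} shows that $w$ is $r^{2-p}$-harmonic for $\Theta(r\,\cdot)$.

In the exceptional case we must also account for $\ell$. Comparing best approximations at successive scales between $1$ and $r$ gives $|\nabla\ell|\le CA$, because $p>1$. Along a solution for $\Theta(r\,\cdot)$, the finite variation part of $\ell(rZ)$ is $r\int\nabla\ell\cdot(v(rZ)-v(0))\,dL$. Its expected total variation on $[0,t]$ is at most
\[
CAr^{1+\theta}\,\EE\int_0^t(1+|Z|)\,dL\le CAr^{1+\theta}(1+|z|+t)\sqrt t .
\]
Thus $w$ is $C(r^{2-p}+r^{1+\theta-p})$-harmonic, with $C$ independent of $r_0$.

In either case Step \ref{step:one} applies if $r_0$ is small enough, and gives $\omega_u(r/2)\le A(r/2)^p$.
\end{step}
By induction $\omega_u(r)=O(r^p)$, as required.
\end{proof}

\subsection{Proofs of the main results}

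\begin{proof}[Proof of Proposition \ref{prop:cone}]
Existence is Lemma \ref{lem:existence}, and the assertion about $d|L|$ is in Lemma \ref{lem:charge}. We first prove uniqueness under the additional hypothesis of Lemma \ref{lem:regularity}, and remove that hypothesis in the last step. Let $\eps$ be small enough for Lemmas \ref{lem:escape} and \ref{lem:regularity}.

\setcounter{step}{0}
\begin{step}[Extremal resolvents]
Fix $\mu>0$ and a continuous function $\varphi$ with compact support in $K$. Let $u_+(z)$ and $u_-(z)$ be the maximum and the minimum of
\[
\EE_\PP\int_0^\infty e^{-\mu t}\varphi(Z(t))\,dt
\]
over $\PP\in\cP(z)$. By Lemma \ref{lem:estimates}, the sets $\cP(z)$ are compact and depend upper semicontinuously on $z$. Hence $u_\pm$ are Borel functions, and there are measurable families $\PP_z^\pm$ of optimizers \cite[\S12.1]{SV}. For every finite stopping time $\tau$,
\begin{equation}\label{eq:DPP}
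u_\pm(z)=\EE_{\PP^\pm_z}\Big[\int_0^\tau e^{-\mu t}\varphi(Z(t))\,dt+e^{-\mu\tau}u_\pm(Z(\tau))\Big].
\end{equation}
One inequality follows by conditioning at $\tau$, and the other by concatenating with the optimizers at $\tau$, as in Krylov's selection argument \cite[\S12.2]{SV}. In particular, $u_\pm$ satisfy \eqref{eq:resolvent} with $C_0=2\|\varphi\|_\infty$. They are continuous by Lemma \ref{lem:Holder}, and they tend to zero at infinity by \eqref{eq:osc}.
\end{step}

\begin{step}[A maximum principle]
Let $w=u_+-u_-\ge0$, and suppose that $w^*=\max w>0$. By \eqref{eq:induction}, the laws $\PP_z^+$ and $\PP_z^-$ agree up to time $T_0$. Hence \eqref{eq:DPP} gives
\begin{equation}\label{eq:w}
w(z)=\EE_{\PP_z^+}\big[e^{-\mu\tau}w(Z(\tau))\big]\quad\text{for finite stopping times }\tau\le T_0 .
\end{equation}
Taking $\tau=T_0\wedge1$, we see that $w<w^*$ off the edge. Thus the maximum is attained at a point $z_0$ of the edge. Since $w$ vanishes at infinity, we also have
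\[
\delta=\inf_{\{\rho=1\}}(w^*-w)>0 .
\]
Let $e$ be the vector that Lemma \ref{lem:regularity} associates with $z_0$. Apply \eqref{eq:w} at $z=z_0+r_ie$, with $\tau=T_0\wedge T_1$. By Lemma \ref{lem:escape},
\[
w(z_0)-w(z_0+r_ie)\ge\delta\,\PP^+_z(T_1<T_0)\ge\delta r_i^\beta .
\]
By \eqref{eq:regularity}, applied to $u_+$ and to $u_-$, the left-hand side is $O(r_i^p)$. This is a contradiction, because $p>\beta$.

Therefore $u_+=u_-$ for all $\mu$ and $\varphi$. By uniqueness of Laplace transforms, the law of $Z(t)$ is the same under all elements of $\cP(z)$, for every $z$ and $t$. By successive conditioning, so are the finite-dimensional distributions of $Z$. Lemma \ref{lem:charge} then gives uniqueness of the law of $(Z,L)$.
\end{step}

\begin{step}[Removal of the additional hypothesis]
The preceding steps prove the proposition in the exceptional case, and in the regular case when $m=0$. The latter includes the transversal equation of $\Theta^0$ on $\Gamma$. So the additional hypothesis of Lemma \ref{lem:regularity} holds for every $m$, and the preceding steps apply in general.
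\end{step}
This completes the induction on the depth.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:cone} holds in every depth. Apply Lemma \ref{lem:localization} with $k=d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kimura}]
Solutions of \eqref{eq:Kimura} spend zero time on the boundary, so we may set $g=0$ there. Given a solution, put
\[
Z=(2\sqrt{X_1},\dots,2\sqrt{X_n},Y),\qquad L_j(t)=\int_0^tX_j^{-1/2}\,ds .
\]
Apply It\^o's formula to $2\sqrt{X_i+h}$ and let $h\downarrow0$. Locally, the drift is dominated by $C(1+\sum_jX_j^{-1/2})$, which is integrable in time. We obtain
\begin{equation}\label{eq:sqrt}
dZ=g\,dt+\sigma\,dW+\sum_{j=1}^nv_j\,dL_j,\qquad Z_j\,dL_j=2\,dt,
\end{equation}
where $v_j$ is the $j$-th column of the matrix \eqref{eq:V}. This is \eqref{eq:main} on $[0,\infty)^n\times\RR^m$, with $\phi_j(z)=z_j$ and $c_j\equiv2$. Assumption \ref{assump} holds, and $\cR=\emptyset$. Uniqueness follows from Theorem \ref{thm:main}.

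Conversely, Theorem \ref{thm:main} provides a strong Markov solution of \eqref{eq:sqrt} for which neither $dt$ nor $dL_j$ charges the boundary. Hence $dL_j=2Z_j^{-1}dt$. By It\^o's formula, $X_i=Z_i^2/4$ and $Y_l=Z_{n+l}$ solve \eqref{eq:Kimura}, and $\int_0^tX_j^{-1/2}ds=L_j(t)<\infty$.
\end{proof}

\end{document}
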